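# Radiation damping, semi-stability and speed quantization of solitary waves in mass-in-mass lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for all positive times, the dynamics near solitary waves of a mass-in-mass lattice whose resonators are light or stiff. The wave radiates an oscillatory wake, loses energy at a rate smaller than every power of the small parameter, and converges locally to an exact solitary wave. For light resonators, with the cubic FPUT potential near the sonic speed or the Toda potential at any supersonic speed, we prove that the rate vanishes only at the antiresonant speeds. So there are no other solitary waves nearby, and the final speed is quantized. Each antiresonant wave is nonlinearly unstable. If slightly amplified it recovers at the rate $1/t$, and if slightly diminished it falls to the next antiresonant wave.

## 1. Introduction

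The mass-in-mass lattice is the system
$$
\ddot U_j=V'(U_{j+1}-U_j)-V'(U_j-U_{j-1})+\kappa(\tilde U_j-U_j),\qquad \mu\ddot{\tilde U}_j=\kappa(U_j-\tilde U_j).\tag{1.1}
$$

**Known results.** Kevrekidis, Stefanov and Xu [9] found an antiresonance condition on the speed under which (1.1) has solitary waves for Hertzian $V$. Faver, Goodman and Wright [5] constructed antiresonant solitary waves for general $V$ in the limits $\mu\to0$ and $\kappa\to\infty$. Away from antiresonance, Faver [4] constructed nanopterons, which are waves with very small periodic ripples at infinity. His method does not decide whether the ripples vanish. For the Cauchy problem, Hadadifard and Wright [8] proved approximation by the monatomic FPUT lattice on bounded time intervals.

Three problems remained.

1. *Are the antiresonant waves unstable?* This was conjectured in [5] from simulations. Formal arguments predict that such "embedded solitons" are semi-stable [17, 13, 15].
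2. *Do solitary waves exist only at antiresonance?* This is asked in [5, 4].
3. *How does a radiating solitary wave evolve?* There are formal and numerical studies [2, 7, 3]. Wright [16] solved a linear model problem, and noted that no rigorous description was known in any system where these waves arise.

**What is new.** We solve the third problem in both limits of [5] (Theorem 2) and deduce semi-stability under a nonvanishing condition (Theorem 3). We then prove that condition (Theorems 4 and 5). For light resonators this answers all three questions (Corollary 6). To my knowledge, these are the first rigorous results on the decay of a radiating solitary wave, and on the semi-stability of an embedded soliton, in a nonlinear lattice.

The results require a high resonator frequency. They do not cover the Hertzian chain without precompression.

We use the exponential weights of Pego and Weinstein [12], the lattice modulation theory of Friesecke and Pego [6], and Mizumachi's device of splitting off a small free solution [10]. The counterterm in Proposition 1 is in the spirit of Beale [1], and the damping law is analogous to the Fermi golden rule of [14]. There are two main new ingredients. One is a remainder estimate relative to the instantaneous wake amplitude, which stays useful where that amplitude vanishes. The other is a Fourier positivity argument that proves an exponentially small quantity is nonzero without computing it.

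## 2. Setting and results

### 2.1 Variables

Let $V$ be smooth, with $V(0)=V'(0)=0$ and $V''(0)=1$. Put
$$\delta f(y)=f(y+\tfrac12)-f(y-\tfrac12),\qquad Mf(y)=\int_{y-1/2}^{y+1/2}f,\qquad \hat f(\xi)=\int e^{-i\xi y}f(y)\,dy .$$
The symbol of $M$ is $S(\xi)=2\sin(\xi/2)/\xi$. The space $H^k_\beta$ has norm $\|\cosh(\beta y)f\|_{H^k}$.

We measure time in units of $\sqrt{1+\mu}$, so our speeds are $\sqrt{1+\mu}$ times those of [5]. With $\bar U=(U+\mu\tilde U)/(1+\mu)$ and $r=\tilde U-U$, set
$$\Omega=(1+\mu)\sqrt{\kappa/\mu},\qquad Q=\delta\bar U,\qquad p=\dot{\bar U},\qquad \zeta=-\frac{\sqrt\mu}{1+\mu}(\dot r+i\Omega r).$$
The state is $u=(Q,p,\zeta)\in\ell^2$, where $Q$ lives on $\mathbb Z+\frac12$ and $p,\zeta$ live on $\mathbb Z$. Functions on $\mathbb R$ are regarded as states by restriction. We write $\|\cdot\|$ for the $\ell^2$ norm.

The strain $\delta U$ equals $Ru:=Q+\sqrt\mu\,\Omega^{-1}\delta\operatorname{Im}\zeta$, and (1.1) becomes
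$$
\dot u=X(u):=X_0u+BV'(Ru),\qquad X_0u=(\delta p,0,i\Omega\zeta),\qquad Bf=(0,\delta f,\sqrt\mu\,\delta f).\tag{2.1}
$$
The energy $H(u)=\sum V(Ru)+\frac12\sum(p^2+|\zeta|^2)$ is conserved.

Fix any $\bar\mu>0$. **Throughout, $0<\mu\le\bar\mu$ and $\Omega$ is large.** This includes both limits of [5]. Constants $C$ do not depend on $\mu$ or $\Omega$.

### 2.2 The monatomic wave

We perturb a stable monatomic wave of speed $c_*>1$, in the following sense.

**(S1)** There is $\beta>0$ with $2\sinh(\beta/2)<c_*\beta$, and a $C^1$ curve $c\mapsto\sigma_c\in H^1_\beta$, for $c$ near $c_*$, of even nonzero solutions of $c^2\sigma=M^2V'(\sigma)$. We have $V''>0$ on the closure of the range of $\sigma_{c_*}$. The energy $E_0(c)$ of $\Phi^0_c=(\sigma_c,-c^{-1}MV'(\sigma_c))$ satisfies $E_0'(c_*)>0$.

Let $e_1(x)$ and $e_2(x)$ be the translates by $x$ of $\partial_y\Phi^0_c$ and $\partial_c\Phi_c^0$ at $c=c_*$. Let $J(Q,p)=(\delta p,\delta Q)$ and $e_i^*=J^{-1}e_i$, where $J$ is inverted by summing from $-\infty$. With the position $x$ of the wave as time variable, the linearized monatomic equation is
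$$
c_*\partial_xv=\mathcal A(x)v:=\big(\delta v_p,\ \delta(V''(\sigma_{c_*}(\cdot-x))v_Q)\big).\tag{2.2}
$$
It has the solutions $e_1$ and $e_2-xe_1/c_*$, and it preserves the pair of conditions
$$\langle v,e_1^*(x)\rangle=\langle v,e_2^*(x)\rangle=0.\tag{2.3}$$
The matrix $\langle e_i,e_j^*\rangle$ has determinant $(E_0'(c_*)/c_*)^2\neq0$.

**(S2)** There are $a\in(0,\beta/2]$ and $b>0$ such that, with $\|v\|_x:=\|e^{a(\cdot-x)}v\|$, solutions of (2.2)–(2.3) satisfy
$$\|v(x)\|_x\le Ce^{-2b(x-x')}\|v(x')\|_{x'}\qquad(x\ge x').$$

We may take $2b\le a$. Properties (S1) and (S2) are known in two cases, collected in [10, §1]:

- the Toda force $V'(r)=e^r-1$, for **every** $c_*>1$ (Mizumachi–Pego [11]);
- any $V$ with $V'''(0)\ne0$, for $c_*$ close to $1$ (Friesecke–Pego [6]).

We assume (S1) and (S2) from now on.

### 2.3 Results

Let $\psi(y)=\pi^{-1/2}e^{-y^2}$, $\Psi(y)=\int_y^\infty\psi$, and $\omega=\Omega/c$.

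**Proposition 1.** *There is a compact interval $I_1$ centered at $c_*$, of length at most $1/3$, with the following property. For large $\Omega$ there are profiles $\Phi_c$, of class $C^1$ in $c\in I_1$, such that $F_c:=V'(R\Phi_c)$ is even and*
$$
-c\Phi_c'=X(\Phi_c)-Y_c,\qquad Y_c=(0,0,cA(c)e^{-i\omega y}\psi),\qquad A(c)=-\frac{2i\sqrt\mu}{c}\sin\frac\omega2\,\hat F_c(\omega).\tag{2.4}
$$
*The difference $\Phi_c-(\Phi^0_c,0)$ and its first derivatives in $y$ and $c$ are $O(\Omega^{-1}e^{-\beta|y|})$. Moreover $|A|\le C\Omega^{-3}$ and $|A'|\le C\Omega^{-2}$.*

Define the energy, the wake and the radiated power by
$$
E(c)=H(\Phi_c),\qquad W_c=(0,0,A(c)e^{-i\omega y}\Psi),\qquad \Gamma(c)=\frac c2|A(c)|^2=\frac{2\mu}{c}\sin^2\!\Big(\frac{\Omega}{2c}\Big)\hat F_c(\omega)^2 .
$$
After shrinking $I_1$ we have $1/C\le E'\le C$. If $\Gamma(c)=0$, then $\Phi_c(\cdot-ct)$ is an exact solitary wave. This happens at the **antiresonant speeds**
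$$c_n=\frac{\Omega}{2\pi n},$$
which are $O(1/\Omega)$ apart. The $\Phi_{c_n}$ are the waves of [5].

**Theorem 2 (radiation damping).** *There are $\Omega_0,d_0,C>0$ and a smaller interval $I\subset I_1$ centered at $c_*$ such that the following holds for $\Omega\ge\Omega_0$. Suppose that $s_0\in I$, $x_0\in\mathbb R$ and*
$$
d:=\big\|(1+(\cdot-x_0)_+)^{1/2}\,\big(u(0)-\Phi_{s_0}(\cdot-x_0)\big)\big\|\le d_0 .\tag{2.5}
$$
*Put $D=d^2+|A(s_0)|^2$. Then $u$ exists for all $t\geq0$. There are $C^1$ functions $s(t)\in I_1$ and $x(t)$, and a function $h\ge0$ with*
$$h(t)\to0,\qquad \sup h^2+\int_0^\infty(1+t)h^2\,dt\le CD,\tag{2.6}$$
*with these properties.*

*(a) The solution is a wave followed by a wake: $\|u-\Phi_s(\cdot-x)\|^2\le C(d+\Omega^{-1})$, and*
$$\big\|e^{-a|\cdot-x|}\big(u-(\Phi_s+W_s)(\cdot-x)\big)\big\|+|\dot x-s|\le C\big(\Omega^{-1}|A(s)|+h\big).$$

*(b) The speed obeys the law*
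$$\Big|\frac d{dt}E(s)+\Gamma(s)\Big|\le C\Big(\Omega^{-1}\Gamma(s)+\Gamma(s)^{1/2}h+h^2\Big).$$

*(c) The limit $c_\infty=\lim s(t)$ exists, $\Gamma(c_\infty)=0$, and $E(c_\infty)\le H(u(0))$. For every $L$,*
$$\|u(t)-\Phi_{c_\infty}(\cdot-x(t))\|_{\ell^2(y\ge x(t)-L)}\to0 .$$

*(d) If $\Gamma(\bar c)=0$ and $H(u(0))>E(\bar c)+CD$, then $s(t)-\bar c\ge\theta/(1+t)$ for some $\theta>0$ and all $t\ge0$.*

**Theorem 3 (classification and semi-stability).** *Let $\Omega\geq\Omega_0$.*

*(a) A traveling wave that satisfies (2.5) is a translate of some $\Phi_c$ with $\Gamma(c)=0$.*

*(b) If $\bar c\in I$ is an isolated zero of $\Gamma$, then $\Phi_{\bar c}$ is orbitally unstable. In fact there is $\epsilon_0>0$ such that **every** solution satisfying (2.5) and $H(u(0))<E(\bar c)$ has*
$$\liminf_{t\to\infty}\ \inf_{x}\|u(t)-\Phi_{\bar c}(\cdot-x)\|\ge\epsilon_0 .$$

*(c) Suppose that $c_n\in I$ and $\hat F_{c_n}(2\pi n)\ne0$, so that $c_n$ is an isolated zero. If $s_0=c_n$, $d$ is small enough (depending on $\mu,\Omega$), and $H(u(0))>E(c_n)+Cd^2$, then $c_\infty=c_n$. As $t\to\infty$,*
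$$s(t)-c_n=\frac{1+O(\Omega^{-1})+o(1)}{\gamma_nt},\qquad \gamma_n=\frac{2\pi^2n^2\mu\,\hat F_{c_n}(2\pi n)^2}{c_n^3E'(c_n)} .$$

It remains to decide whether $\hat F_c(\omega)$ vanishes. Consider the following condition.

**(P)** $V'(r)=r+N(r)$, where $N(r)=\sum_{k\ge2}a_kr^k$ is entire, $a_k\ge0$ and $a_2>0$. Also $\hat\sigma_c\ge0$ for $c\in I_1$.

By Lemma 8, (P) holds for all Toda waves and for the near-sonic waves of every force of this form, including $V'(r)=r+r^2$.

**Theorem 4 (nonvanishing).**

*(a) (Light resonators.) Assume (P) and fix $\bar\kappa$. If $\kappa\le\bar\kappa$ and $\Omega$ is large enough, then $\hat F_c(\Omega/c)\ne0$ for **all** $c\in I_1$.*

*(b) (Stiff resonators.) Assume (P) and fix $c\in I$. For all $\mu\in(0,\bar\mu]$ outside a countable set, $\hat F_c(2\pi n)\ne0$ whenever $\Omega=2\pi nc\ge\Omega_0$.*

*(c) (General potentials.) Let $V$ be real analytic near the closure of the range of $\sigma_{c_*}$, with $I_1$ chosen small. For $(\mu,\Omega)\in(0,\bar\mu]\times(\Omega_0,\infty)$ outside a closed null set, $\Gamma$ has finitely many zeros in $I$. All the corresponding solitary waves are then unstable.*

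Part (c) applies to near-sonic waves in precompressed Hertzian chains.

**Theorem 5 (Toda asymptotics).** *Let $V'(r)=e^r-1$ and $c=\sinh k/k$. If $\Omega$ is large and $\mu\Omega$ is small, then uniformly on $I_1$,*
$$\hat F_c(\omega)=\frac{\pi c^2\omega}{\sinh(\pi\omega/2k)}\big(1+O(\mu\Omega)\big).$$
*In particular, for fixed $\kappa$ and $\mu\to0$,*
$$\Gamma(c)=8\pi^2\kappa c\,\sin^2\!\Big(\frac\Omega{2c}\Big)\,e^{-\pi\Omega/\sinh k}\,\big(1+O(\sqrt\mu)\big).$$

**Corollary 6 (speed quantization).** *Take $V'(r)=r+r^2$ with $c_*$ near $1$, or $V'(r)=e^r-1$ with any $c_*>1$. Fix $\kappa$ and let $\mu$ be small enough. Then:*

- *The only traveling waves satisfying (2.5) are translates of the antiresonant waves.*
- *Every solution satisfying (2.5) converges to an antiresonant wave, in the sense of Theorem 2(c). The limit is $\Phi_{c_n}$ whenever $E(c_n)+CD<H(u(0))<E(c_{n-1})$.*
- *For $c_n\in I$ and all small $\varepsilon>0$, the solution with data $(1+\varepsilon)\Phi_{c_n}$ converges to $\Phi_{c_n}$, with $s(t)-c_n\asymp1/t$. The solution with data $(1-\varepsilon)\Phi_{c_n}$ converges to $\Phi_{c_{n+1}}$.*

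In particular, the ripples of the near-sonic nanopterons of [4] are nonzero for small $\mu$. Otherwise those waves would be non-antiresonant solitary waves satisfying (2.5).

## 3. Proof of Proposition 1

Since $M^2$ gains two derivatives, $c\mapsto\sigma_c$ is $C^1$ into every $H^k_\beta$.

We first show that $\mathcal L=c_*^2-M^2V''(\sigma_{c_*})$ is invertible on the even functions in $H^k_\beta$. On the strip $|\operatorname{Im}\xi|\le\beta$ we have $|S|\le2\sinh(\beta/2)/\beta<c_*$. So $\mathcal L$ is a compact perturbation of the invertible operator $c_*^2-M^2$.

Suppose $\mathcal L\phi=0$ with $\phi$ even. Then $v(x)=(\phi,-c_*^{-1}M(V''(\sigma_{c_*})\phi))(\cdot-x)$ solves (2.2). By (S2) there are constants $k_1,k_2$ such that
$$\|v-k_1e_1-k_2(e_2-xe_1/c_*)\|_x\to0.$$
Boundedness of $\|v\|_x$ forces $k_2=0$. Then $\|v-k_1e_1\|_x$ is periodic in $x$ and tends to zero, so $\phi=k_1\sigma_{c_*}'$. By parity, $\phi=0$. Hence $\mathcal L$ is invertible, and the same holds for $c$ in a small interval $I_1$.

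Define $K_\omega$ by
$$\widehat{K_\omega f}(\xi)=i\,\frac{\hat f(\xi)-\hat f(-\omega)\hat\psi(\xi+\omega)}{\xi+\omega}.$$
The singularity is removable, and $Z=K_\omega f$ solves $-Z'-i\omega Z=f-\hat f(-\omega)e^{-i\omega y}\psi$. For $l\in\{0,1\}$, $0\le j\le l+1$ and $k\geq j$,
$$\|\partial_\omega^lK_\omega\|_{H^k_\beta\to H^{k-j}_\beta}\le C\omega^{-j}.\tag{3.1}$$
To see this, apply Plancherel's theorem on the lines $\operatorname{Im}\xi=\pm\beta$. There $(1+|\xi|)^{-j}|\xi+\omega|^{-l-1}\le C\omega^{-j}$, which handles the first term. For the second, use $|\hat f(-\omega)|+|\hat f'(-\omega)|\le C\omega^{-k}\|f\|_{H^k_\beta}$ and the Gaussian decay of $\hat\psi$.

Consider the equation
$$c^2\rho=M^2F+\frac\mu\omega\,\delta\operatorname{Im}K_\omega\delta F,\qquad F=V'(\rho).\tag{3.2}$$
For real even $\rho$, its Fourier transform is
$$
c^2\hat\rho=\lambda\hat F-\mu S(\omega)\hat F(\omega)\sin\frac\xi2\sum_\pm\frac{\hat\psi(\xi\pm\omega)}{\xi\pm\omega},\qquad \lambda(\xi)=S(\xi)^2\Big(1+\frac{\mu\xi^2}{\xi^2-\omega^2}\Big).\tag{3.3}
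$$
So (3.2) preserves evenness. At antiresonance $S(\omega)=0$, and it is the equation solved in [5].

By (3.1), the last operator in (3.2) has norm $O(\mu/\omega)$ on $H^k_\beta$. The contraction principle gives a locally unique even solution $\rho_c$, of class $C^1$ in $(c,\mu,\Omega)$, with
$$\|\rho_c-\sigma_c\|_{H^3_\beta}\le C\mu/\omega.\tag{3.4}$$
Differentiate (3.2) in $c$ and use (3.1) with $l=j=1$. This gives $\|\partial_c(\rho_c-\sigma_c)\|_{H^2_\beta}\le C/\Omega$.

Now set
$$\Phi_c=\big(c^{-2}M^2F,\ -c^{-1}MF,\ c^{-1}\sqrt\mu\,K_\omega\delta F\big).$$
Then $R\Phi_c=\rho_c$, and (2.4) holds. By (3.1), the last component is $O(1/\Omega)$ in $H^2_\beta$, and its $c$-derivative is $O(1/\Omega)$ in $H^1_\beta$. Sobolev embedding gives the pointwise bounds. The bounds on $A$ and $A'$ hold because $F_c$ is bounded in $H^3_\beta$ and $\partial_cF_c$ is bounded in $H^2_\beta$. ∎

## 4. The dynamics

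### 4.1 Small solutions fall behind

Let $u^\circ$ solve (2.1) with data $u(0)-\Phi_{s_0}(\cdot-x_0)$. By energy conservation it is global, and $\|u^\circ(t)\|\le Cd$. Put $\vartheta=(c_*-1)/3$. The next lemma adapts the virial lemma of [10].

**Lemma 7.** *Let $d$ and $1/\Omega$ be small. Suppose that $x(0)=x_0$ and $1+2\vartheta\le\dot x\le2c_*$ on $[0,T)$. Then $g(t)=\|e^{-a|\cdot-x(t)|}u^\circ(t)\|$ satisfies*
$$\int_0^T(1+t)g^2\,dt\le Cd^2.$$
*If $T=\infty$, then $g\to0$, and $\|u^\circ(t)\|_{\ell^2(y\ge x(t)-L)}\to0$ for each $L$.*

*Proof.* Choose $a_1\in(0,a]$ with $e^{a_1/2}<1+\vartheta$, and let $\chi_0(y)=(1+e^{-a_1y})^{-1}$. Let $\chi=\chi_0(\cdot-\bar x(t))$, where $\bar x$ is any path with speed in $[1+\vartheta,2c_*]$.

In this proof $p$, $\zeta$ and $F=V'(Ru^\circ)$ refer to $u^\circ$. Let $\mathsf e$ equal $V(Ru^\circ)$ at half-integers and $\frac12(p^2+|\zeta|^2)$ at integers. Define
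$$\mathcal F(f)=\sum_{j\in\mathbb Z}\sum_\pm|\chi(j\pm\tfrac12)-\chi(j)|\,F(j\pm\tfrac12)f(j).$$
Since $\frac d{dt}Ru^\circ=\delta(p+\sqrt\mu\operatorname{Re}\zeta)$, summation by parts gives
$$\frac d{dt}\sum\chi\mathsf e=-\dot{\bar x}\sum\chi'\mathsf e-\mathcal F(p+\sqrt\mu\operatorname{Re}\zeta).$$
Because $|\chi''|\le a_1\chi'$, we have $|\mathcal F(p)|\le e^{a_1/2}(1+Cd)\sum\chi'\mathsf e$. To remove the other flux term, use $\operatorname{Re}\zeta=\Omega^{-1}\frac d{dt}\operatorname{Im}\zeta$ and put
$$\mathcal I=\sum\chi\mathsf e+\sqrt\mu\,\Omega^{-1}\mathcal F(\operatorname{Im}\zeta).$$
Then $\mathcal I\asymp\sum\chi|u^\circ|^2$, and
$$\dot{\mathcal I}\le-\big(1+\vartheta-e^{a_1/2}-Cd-C/\Omega\big)\sum\chi'\mathsf e\le-C^{-1}\sum\chi'|u^\circ|^2 .$$

Given $t_1<T$, let $\bar x$ have speed $1+\vartheta$ before $t_1$ and equal $x$ from $t_1$ on. Then $\bar x(0)\ge x_0+\vartheta t_1$, so
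$$\sum\chi_0(\cdot-x(t_1))|u^\circ(t_1)|^2+\int_{t_1}^Tg^2\le C\sum\chi_0(\cdot-x_0-\vartheta t_1)|u^\circ(0)|^2 .$$
The right side is at most $Cd^2$ and tends to zero as $t_1\to\infty$. By (2.5), its integral over $t_1>0$ is also at most $Cd^2$. The lemma follows. ∎

### 4.2 Proof of Theorem 2

We choose a small $\epsilon>0$, put $I=[c_*-\epsilon/2,c_*+\epsilon/2]$, and then take $d_0$ and $1/\Omega_0$ small depending on $\epsilon$. The constants $C$ below do not depend on $\epsilon$.

**Step 1: decomposition.** Write
$$u=\Phi+w,\qquad w=W+u^\circ+v,\qquad \Phi=\Phi_{c(t)}(\cdot-x(t)),\qquad W=W_{c(t)}(\cdot-x(t)).$$
Here $w\in\ell^2$, while $W$ and $v$ are bounded and need not decay on the left. The norm $\|v\|_x$ is finite, because $u-u^\circ$ solves a linear lattice equation with bounded coefficients and exponentially localized data.

We choose $c(t)$ and $x(t)$ so that $v^\flat:=(v_Q,v_p)$ satisfies (2.3). At $t=0$ this holds with $(c,x)=(s_0,x_0)$. Indeed $v(0)=-W$, so that $v^\flat(0)=0$ and $\|v(0)\|_{x_0}\le CA_0$, where $A_0=|A(s_0)|$.

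Let $[0,T)$ be the maximal interval on which the decomposition exists with
$$|c-c_*|<\epsilon,\qquad\|v\|_x<\epsilon,\qquad\|w\|<\epsilon.\tag{4.1}$$
Under these bounds, the Jacobian of (2.3) in $(x,c)$ is, up to signs, $\langle e_i,e_j^*\rangle+O(\epsilon)$. By the implicit function theorem, $c$ and $x$ are $C^1$, and $T=\infty$ will follow once we improve (4.1).

**Step 2: the remainder is small relative to the wake.** Write $A=A(c(t))$, $\rho=R\Phi$ and $\Theta=\Phi+W$. The wake cancels $Y_c$ in (2.4), so $-c\Theta'=X_0\Theta+BV'(\rho)$. Therefore
$$\dot v=X_0v+BG-\dot c\,\partial_c\Theta+(\dot x-c)\Theta',\qquad G=V'(Ru)-V'(\rho)-V'(Ru^\circ).\tag{4.2}$$
Split $G$ as
$$\big[V'(Ru)-V'(\rho+Ru^\circ)\big]+\big[V'(\rho+Ru^\circ)-V'(\rho)-V'(Ru^\circ)\big].$$
The first bracket equals $(V''(\sigma_{c_*}(\cdot-x))+O(\epsilon))\,R(v+W)$. The second is $O(|\rho||Ru^\circ|)$. The key point is that $\zeta$ enters $R$ with a factor $\Omega^{-1}$. Since $2a\le\beta$, we obtain
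$$\|G-V''(\sigma_{c_*}(\cdot-x))v_Q\|_x\le C\epsilon\|v\|_x+Cq_0,\qquad q_0:=\Omega^{-1}|A|+g.$$

Put $m=|\dot c|+|\dot x-c|$. The first two components of (4.2) read
$$\dot v^\flat=\frac{\dot x}{c_*}\mathcal A(x)v^\flat+\big\{f-\dot c\,e_2+(\dot x-c)e_1\big\},\qquad\|f\|_x\le C\epsilon(\|v\|_x+m)+Cq_0 .$$
The flow (2.2) preserves (2.3). So differentiating (2.3) shows that the term in braces satisfies (2.3) as well. This gives $m\le C\|f\|_x$, and hence
$$m+\|f\|_x\le C\epsilon\|v\|_x+Cq_0.\tag{4.3}$$
In particular $\dot x=c_*+O(\epsilon)$, so Lemma 7 applies.

Apply Duhamel's formula and (S2) to $v^\flat$. For $v_\zeta$, the free flow is multiplication by $e^{i\Omega t}$, and the moving weight supplies decay at rate $a\dot x\ge2b$. The norms $\|\partial_c\Theta\|_x$ and $\|\Theta'\|_x$ are bounded, by Proposition 1. With $*$ denoting convolution on $[0,t]$, we get
$$
\begin{aligned}
\|v^\flat\|_x&\le Ce^{-2bt}*(\epsilon\|v\|_x+q_0),\\
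\|v_\zeta\|_x&\le Ce^{-2bt}A_0+Ce^{-2bt}*(\|v^\flat\|_x+\epsilon\|v\|_x+q_0).
\end{aligned}\tag{4.4}
$$

For $\phi\geq0$ write $[\phi]=e^{-bt}*\phi$. Then $e^{-2bt}*\phi\le[\phi]$ and $[e^{-2bt}*\phi]\le[\phi]/b$. Apply $[\cdot]$ to (4.4), substitute the first inequality into the second, and absorb the $\epsilon$ terms. Together with (4.3), this gives
$$[\|v\|_x]+[m]\le C\big(e^{-bt}A_0+\Omega^{-1}[|A|]+[g]\big).$$
Since $|\dot A|\le C\Omega^{-2}m$, we also have
$$[|A|]\le b^{-1}\big(|A|+[|\dot A|]\big)\le C|A|+C\Omega^{-2}[m].$$
Absorb $[m]$ and return to (4.3) and (4.4). The result is the pointwise estimate
$$\|v\|_x+m\le Cq,\qquad q:=\Omega^{-1}|A|+h,\qquad h:=e^{-bt}A_0+g+[g].\tag{4.5}$$
By Lemma 7 and $[g]^2\le[g^2]/b$, the function $h$ satisfies the bound in (2.6) on $[0,T)$. If $T=\infty$, then $h\to0$.

**Step 3: energy balance.** Estimate (4.5) bounds $\dot c$ linearly in $A$, whereas the damping is quadratic. To capture it, define
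$$\mathcal E=H(\Phi)+dH(\Phi)w .$$
By (4.1) and the convexity in (S1),
$$H(u)-\mathcal E\asymp\|w\|^2.\tag{4.6}$$
We have $\dot{\mathcal E}=dH(\Phi)\dot u+d^2H(\Phi)(\dot\Phi,w)$. Also $\dot u=X(\Phi)+dX(\Phi)w+B\mathcal N$, with $|\mathcal N|\le C|Rw|^2$ pointwise. Use the identity $dH\cdot X=0$ and its derivative in the direction $w$. They give
$$\dot{\mathcal E}=d^2H(\Phi)\big(\dot\Phi-X(\Phi),w\big)+dH(\Phi)B\mathcal N,$$
where, by (2.4),
$$\dot\Phi-X(\Phi)=-Y_c(\cdot-x)+\dot c\,\partial_c\Phi-(\dot x-c)\Phi' .$$

Every term of $\dot{\mathcal E}$ contains a factor that decays like $e^{-\beta|y-x|}$. In the norm $\|e^{-a|\cdot-x|}\cdot\|$, both $w-W$ and $Rw$ are $O(q)$, and $W$ is $O(|A|)$. So the main term is the pairing of the $\zeta$-components of $Y_c$ and $W$:
$$\dot{\mathcal E}=-c|A|^2\sum_{j\in\mathbb Z}(\psi\Psi)(j-x)+O\big(q(|A|+q)\big).$$
The sum is 1-periodic in $x$, with mean $\int\psi\Psi=\frac12$. Write it as $\frac12+\Pi'(x)$ with $\Pi$ periodic. Then
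$$\frac d{dt}\big(\mathcal E+|A|^2\Pi(x)\big)=-\Gamma(c)+O\big(q(|A|+q)\big).\tag{4.7}$$

The $\zeta$-component of $\Phi$ is $O(1/\Omega)$. Hence $dH(\Phi)W=O(|A|/\Omega)$. For the same reason, (2.4) gives
$$\partial_xH(\Phi_c(\cdot-x))=-c^{-1}dH(\Phi)Y_c(\cdot-x)=O(|A|/\Omega).$$
Since $H(\Phi_c(\cdot-x))$ is periodic in $x$, it follows that $\mathcal E=E(c)+O(q)$. We may therefore define $s(t)\in I_1$ by
$$E(s)=\mathcal E+|A|^2\Pi(x).\tag{4.8}$$
Then $|s-c|\le Cq$ and $|A(s)-A(c)|\le C\Omega^{-2}q$. Consequently $q\le C(\Omega^{-1}|A(s)|+h)$. Now (4.7) gives (b), and (4.5) gives the second estimate in (a), on $[0,T)$. By (4.6),
$$E(s(0))=H(u(0))+O(D).\tag{4.9}$$

**Step 4: zeros of $\Gamma$ are barriers.** From (b) and Young's inequality,
$$-2\Gamma(s)-Ch^2\le\frac d{dt}E(s)\le-\tfrac12\Gamma(s)+Ch^2.\tag{4.10}$$
Let $\Gamma(\bar c)=0$ and $z=s-\bar c$. Since $\Gamma(s)\le C\Omega^{-4}z^2$, we have $\dot z\ge-z^2-C_1h^2$. By (2.6),
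$$P(t):=C_1\int_t^Th^2\le\frac{C_2D}{1+t}.$$
We claim that
$$\theta:=z(0)/3>C_2D\quad\Longrightarrow\quad z(t)-P(t)>\frac{\theta}{1+t}\ \text{ on }[0,T).\tag{4.11}$$
The conclusion holds at $t=0$. Also $\theta\le1/9$, since $|I_1|\le1/3$. At a first time of equality we would have $0<z\le2\theta/(1+t)$, and so
$$\frac d{dt}(z-P)\ge-\frac{4\theta^2}{(1+t)^2}>\frac d{dt}\frac\theta{1+t}.$$
This is impossible, which proves (4.11).

**Step 5: conclusion.** Apply (4.11) with $\bar c$ the largest antiresonant speed below $s(0)-3C_2D$. Together with the upper bound in (4.10), this gives
$$|s(t)-s_0|\le C(d+\Omega^{-1})\quad\text{on }[0,T).$$
The same bound holds for $|c-s_0|$, and by (4.5) for $\|v\|_x$. By (4.6), (4.8), (4.9) and conservation of $H$, it also holds for $\|w\|^2$. This improves (4.1). Thus $T=\infty$, and (a) and (b) are proved. Part (d) follows from (4.9) and (4.11).

By (4.10), $E(s)-C\int_0^th^2$ is nonincreasing and bounded, and $\int_0^\infty\Gamma(s)\,dt<\infty$. So $s$ converges to a zero $c_\infty$ of $\Gamma$. Then $A$, $q$ and $\|v\|_x$ tend to zero, and Lemma 7 gives the convergence in (c). Finally, $E(c_\infty)=\lim\mathcal E\le H(u(0))$ by (4.6). ∎

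### 4.3 Proof of Theorem 3

(a) Let the wave have speed $c$. It has finite energy, and the limit in Theorem 2(c) is nonzero, so $x(t)-ct$ is bounded. As $\dot x\to c_\infty$, we get $c=c_\infty$. For integers $l$ we have $u(l/c)(\cdot+l)=u(0)$. Let $l\to\infty$ along a subsequence on which $x(l/c)-l$ converges. Then Theorem 2(c) shows that $u(0)$ is a translate of $\Phi_{c_\infty}$.

(b) Let $c'$ be the largest zero of $\Gamma$ below $\bar c$. By Theorem 2(c), $c_\infty\le c'$. Suppose that $u(t_l)$ is within $\varepsilon\le1$ of a translate of $\Phi_{\bar c}$ along a sequence $t_l\to\infty$. Shift by $\lfloor x(t_l)\rfloor$ and take pointwise limits along a subsequence. By Fatou's lemma, a translate of $\Phi_{c_\infty}$ lies within $\varepsilon$ of either $0$ or a translate of $\Phi_{\bar c}$. All translates of an exact wave have the same energy, so
$$C\varepsilon\ge\min\{\min_{I_1}E,\ E(\bar c)-E(c')\}>0.$$

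(c) Here $D=d^2$. Theorem 2(d) gives $z:=s-c_n\ge\theta/(1+t)$. Also $E(c_\infty)\le E(c_n)+Cd$. Since the zero $c_n$ is isolated, $c_\infty=c_n$ for small $d$.

Now $\Gamma(s)/E'(s)=\gamma_nz^2(1+o(1))$, so Theorem 2(b) yields
$$\frac d{dt}\frac1z=\gamma_n\big(1+O(\Omega^{-1})+o(1)\big)+O_\theta\big((1+t)h+(1+t)^2h^2\big).$$
By (2.6) and dominated convergence, $\int_0^t(1+t')^2h^2\,dt'=o(t)$. By Cauchy–Schwarz, $\int_0^t(1+t')h\,dt'=o(t)$ too. Integrating gives the claim. ∎

## 5. Nonvanishing of the radiation

### 5.1 Preliminaries

Write $f\star g=(2\pi)^{-1}f*g$, where convolution is now on $\mathbb R$. Let $f_-=\max(-f,0)$, and let $N$ be as in (P).

Suppose $\phi$ is real and even, with $\|\hat\phi\|_{L^1}\le C$. Compare $\widehat{N(\phi)}=\sum a_k\hat\phi^{\star k}$ with the nonnegative function $\sum a_k|\hat\phi|^{\star k}$, replacing one factor at a time. Young's inequality gives
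$$\|(\widehat{N(\phi)})_-\|_{L^1}\le C\|\hat\phi_-\|_{L^1}.\tag{5.1}$$
If also $\|\hat\phi\|_{L^\infty}\le C$, the same comparison gives, pointwise,
$$\widehat{N(\phi)}\ge a_2|\hat\phi|\star|\hat\phi|-C\|\hat\phi_-\|_{L^1}.\tag{5.2}$$

For $0<\alpha<\beta$ put $\phi^\alpha=e^{\alpha y}\phi$. Its Fourier transform is $\hat\phi(\cdot+i\alpha)$. For real even $\phi\in H^1_\beta$, write $\phi=\operatorname{sech}(\alpha y)\cdot\cosh(\alpha y)\phi$. The transform of $\operatorname{sech}(\alpha y)$ is $\frac\pi\alpha\operatorname{sech}\frac{\pi\xi}{2\alpha}$, so
$$|\hat\phi(\xi+i\eta)|\le C_\alpha\int e^{-\pi|\xi-\xi'|/(2\alpha)}|\hat\phi(\xi'+i\alpha)|\,d\xi'\qquad(|\eta|\le\alpha/2).\tag{5.3}$$

Finally, for $\tau\geq0$ and $0\le\Lambda\le\infty$, the norm
$$|\phi|_{\tau,\Lambda}=\frac1{2\pi}\int e^{\tau\min(|\xi|,\Lambda)}|\hat\phi(\xi)|\,d\xi$$
is submultiplicative.

**Lemma 8.** *We have $\hat\sigma_c\ge0$ for all Toda waves. The same holds for the Friesecke–Pego waves of any force of the form in (P), if $c$ is close to $1$.*

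*Proof.* For Toda, $V'(\sigma_c)=\sinh^2k\,\operatorname{sech}^2ky$ has a positive transform, and $c^2\hat\sigma_c=S^2\widehat{V'(\sigma_c)}$.

In the second case put $\varepsilon^2=c^2-1$ and $\sigma_c(y)=\varepsilon^2\phi(\varepsilon y)$. By [6, Part I], $\phi$ converges in $H^1$ to a positive $\operatorname{sech}^2$ profile as $\varepsilon\to0$. The profile equation is $\hat\phi=m_\varepsilon\hat G$, where $G=\sum a_k\varepsilon^{2k-4}\phi^k$ and
$$0\le m_\varepsilon(\xi)=\frac{\varepsilon^2S(\varepsilon\xi)^2}{1+\varepsilon^2-S(\varepsilon\xi)^2}\le\frac1{1+\xi^2/12}.$$
Here we used $S(\xi)^{-2}\ge1+\xi^2/12$.

The function $\hat G$ converges uniformly to a strictly positive function. So for fixed $L$ and small $\varepsilon$, $\hat\phi\ge0$ on $[-L,L]$. Then (5.1) gives $\|\hat\phi_-\|_{L^1}\le CL^{-2}\|\hat\phi_-\|_{L^1}$. Taking $L$ large shows that $\hat\phi_-=0$. ∎

### 5.2 Proof of Theorem 4(a)

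Suppose the statement is false. Then there is a sequence of parameters with
$$\omega\to\infty,\qquad \mu\omega^2\le K,\qquad c\to\bar c,\qquad \hat F_c(\omega)=0.$$
We omit the index, and all assertions hold far enough along the sequence. Put $\sigma=\sigma_{\bar c}$, $G=N(\rho)$ and $G_0=N(\sigma)$. By (3.4), $\rho\to\sigma$ and $G\to G_0$ in $H^3_\beta$.

We will find a zero of $\hat G$ near $\omega$. That zero forces the negative part of $\hat\rho$ to be extremely small, and positivity then rules the zero out.

**Step 1: the multiplier.** By (3.3), $c^2\hat\rho=\lambda\hat F$. Since $F=\rho+G$,
$$\hat\rho=\mathsf m\,\hat G,\qquad\mathsf m=\frac\lambda{c^2-\lambda}.$$
Let $\mathcal B=\{\xi\in\mathbb R:\ ||\xi|-\omega|\le4K/\omega\}$. For real $\xi\notin\mathcal B$ we have $|\mu\xi^2/(\xi^2-\omega^2)|\le\mu+\frac14\le\frac12$ and $\lambda\le1$. Hence
$$C^{-1}S^2\le\mathsf m\le CS^2\quad\text{on }\mathbb R\setminus\mathcal B.\tag{5.4}$$
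On a line $\operatorname{Im}\xi=\alpha\in(0,\beta)$ we have $|\xi^2-\omega^2|\ge\alpha\omega$. So $\lambda=S^2(1+o(1))$ there, and
$$|\mathsf m(\xi+i\alpha)|\le C(1+|\xi|)^{-2}.\tag{5.5}$$

Likewise $\hat\sigma=\mathsf m_0\hat G_0$ with $\mathsf m_0=S^2/(\bar c^2-S^2)$. This multiplier satisfies (5.4) on all of $\mathbb R$, and (5.5). Since $\hat\sigma$ is nonnegative, analytic and nonzero, $\hat G_0>0$ everywhere. Hence $\hat\sigma>0$ on $(-2\pi,2\pi)$.

There is a point $\xi_*\in[\omega,\omega+4K/\omega]$ with $\hat G(\xi_*)=0$. If $\sin(\omega/2)=0$, then $\lambda$ is regular at $\omega$, so $\hat\rho(\omega)=0$ and we take $\xi_*=\omega$. Otherwise $\lambda\to+\infty$ as $\xi\downarrow\omega$, so $\lambda(\xi_*)=c^2$ somewhere in the interval. Then $(c^2-\lambda)\hat\rho=\lambda\hat G$ gives $\hat G(\xi_*)=0$.

**Step 2: the negative part.** Let $\nu=\|\hat\rho_-\|_{L^1}$. For fixed $L$ we have $\hat G>0$, and so $\hat\rho\ge0$, on $[-L,L]$. By (5.1) and (5.4),
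$$\nu\le\int_{\mathcal B}|\hat\rho|+CL^{-2}\nu .$$
Taking $L$ large gives $\nu\le2\int_{\mathcal B}|\hat\rho|$. Now evaluate (5.2) at $\xi_*$, and use $\hat\rho\ge1/C$ on $[-2,2]$. We obtain
$$\int_{\omega-1}^{\omega+1}|\hat\rho|\le C\nu\le\frac{C_3}\omega\sup_{\mathcal B}|\hat\rho|.\tag{5.6}$$

**Step 3: supermultiplicativity.** Put $\underline G(\xi)=\min_{|t|\le2}\hat G(\xi+t)$, and define $\underline G_0$ in the same way. If $\xi_1,\xi_2\ge1$ and $\underline G(\xi_1),\underline G(\xi_2)\ge0$, then
$$\underline G(\xi_1+\xi_2)\ge\frac{\underline G(\xi_1)\,\underline G(\xi_2)}{C_4\,\xi_1^2\xi_2^2}-C_4\nu .\tag{5.7}$$
Indeed, for $|t|\le2$ the convolution in (5.2) at $\xi_1+\xi_2+t$ is at least
$$\frac1{2\pi}\int_{-1}^1|\hat\rho(\xi_1+\tfrac t2+z)|\,|\hat\rho(\xi_2+\tfrac t2-z)|\,dz .$$
Outside a set of $z$ of measure $O(1/\omega)$, we can apply (5.4) to both factors. The integral of the resulting product of two shifted $\sin^2$ functions is bounded below, uniformly in the shifts. This proves (5.7). The same inequality holds for $\underline G_0$ with $\nu=0$.

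Take $C_4\geq1$ and $C_5=41C_4$. Let $L\ge1$ and $\tau_2>0$, and consider the inequality
$$\underline G(\xi)\ge C_5\,\xi^4e^{-\tau_2\xi}.\tag{5.8}$$

*If (5.8) holds at $\xi=L$, it holds at every $\xi\in L\mathbb N$ with $C_4\nu\le e^{-\tau_2\xi}$.*

This follows by induction. Split $\xi=kL$ into $\xi_1=\lfloor k/2\rfloor L$ and $\xi_2=\lceil k/2\rceil L$. Then $\xi_1\xi_2\ge\frac29\xi^2$, so the first term on the right of (5.7) is at least twice the right side of (5.8).

Apply this to $\underline G_0$, with $L=1$ and $\tau_2$ large. It shows that $\hat G_0$ decays at most exponentially. Therefore
$$\tau:=\sup\{\tau'\ge0:\ |\sigma|_{\tau',\infty}<\infty\}$$
is finite. Fix $0<\alpha<\min(\beta,\frac12)$ with $\alpha\tau\le1$, and set
$$\gamma=\frac{\alpha}{12C_3},\qquad\tau_1=\max(\tau-\gamma,0),\qquad\tau_2=\tau+\gamma .$$

**Step 4: an upper bound.** We claim that
$$|\hat\rho(\xi+i\eta)|\le Ce^{-\tau_1|\xi|}\qquad(|\eta|\le\alpha/2).\tag{5.9}$$
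Abbreviate $|\cdot|_\Lambda=|\cdot|_{\tau_1,\Lambda}$. We know that $|\sigma|_\infty<\infty$, and $G_0^\alpha=\sigma^\alpha\cdot N(\sigma)/\sigma$. Splitting frequencies at $|\xi|=L$ and using (5.5) gives, for finite $\Lambda$,
$$|\sigma^\alpha|_\Lambda\le e^{\tau_1L}|\sigma^\alpha|_0+CL^{-2}|\sigma^\alpha|_\Lambda .$$
Take $L$ large and let $\Lambda\to\infty$. This shows $|\sigma^\alpha|_\infty<\infty$.

Next suppose that $|\rho^\alpha-\sigma^\alpha|_\Lambda\le1$ for some finite $\Lambda$. By (5.3), $|\rho|_\Lambda\le C$, and hence $|G^\alpha|_\Lambda\le C$. The same splitting gives
$$|\rho^\alpha-\sigma^\alpha|_\Lambda\le e^{\tau_1L}|\rho^\alpha-\sigma^\alpha|_0+CL^{-2}\le\tfrac12,$$
once $L$ is fixed large and we are far along the sequence. Neither choice depends on $\Lambda$. By continuity in $\Lambda$, starting at $\Lambda=0$, the bound holds for all $\Lambda$. Now (5.3) gives (5.9).

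**Step 5: $\nu$ is much smaller than $e^{-\tau\omega}$.** For $\xi\in\mathcal B$ with $\xi>0$, and for $T\geq1$,
$$\hat\rho(\xi)=\int_{-1/2}^{1/2}\hat\rho(\xi+z)\,e^{-Tz^2}\frac{\sin Tz}{\pi z}\,dz+O\big(e^{-\tau_1\omega-\alpha T/4}\big).$$
To prove this, indent the path at $0$ and split the sine into exponentials. Move the two paths to the other three sides of the rectangles of height $\alpha/2$ above and below $[-\frac12,\frac12]$. The residue at $0$ gives $\hat\rho(\xi)$. On the new paths $|e^{\pm iTz-Tz^2}|\le e^{-\alpha T/4}$, and (5.9) applies.

Take $T=\omega/C_3$. By (5.6), the integral is at most $\pi^{-1}\sup_{\mathcal B}|\hat\rho|$ in absolute value. Absorbing it, and using (5.6) again, we get
$$\nu\le C\sup_{\mathcal B}|\hat\rho|\le Ce^{-(\tau_1+3\gamma)\omega}=o(e^{-\tau_2\omega}).\tag{5.10}$$

**Step 6: contradiction.** By the definition of $\tau$, there are arbitrarily large integers $L$ with
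$$\int_L^{L+1}\hat\sigma\ge e^{-(\tau+\gamma/2)L}.$$
Also $\underline G_0(L)\ge C^{-1}\int_L^{L+1}\hat\sigma$, because $\hat\sigma\ge1/C$ on $[-3,3]$. So we can fix $L$ with $\underline G_0(L)>C_5L^4e^{-\tau_2L}$. By convergence, $\underline G$ satisfies (5.8) at $L$. By Step 3 and (5.10), it satisfies (5.8) at every multiple of $L$ up to $\omega$.

Write $\omega=\xi_1+\xi_2$ with $\xi_1\in L\mathbb N$ and $\xi_2\in[1,L+1]$. Then $\underline G(\xi_2)$ is bounded below by a positive constant. So (5.7) and (5.10) give
$$\underline G(\omega)\ge C^{-1}e^{-\tau_2\omega}-C_4\nu>0 .$$
This contradicts $\hat G(\xi_*)=0$. ∎

### 5.3 Proofs of Theorem 4(b), (c) and Corollary 6

The construction of $\rho_c$ in Section 3 works for all real $\mu$ with $|\mu|<\bar\mu+1$. The operator $K_\omega$ is analytic in $\omega$. If $V$ is analytic, so is the map $\rho\mapsto V'(\rho)$ on the Banach algebra $H^3_\beta$. By the analytic implicit function theorem, $\hat F_c(\Omega/c)$ is then real analytic in $(c,\mu,\Omega)$. At $\mu=0$ it equals $\widehat{V'(\sigma_c)}(\Omega/c)$.

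Under (P) this value is positive. So for fixed $c$ and $n$, the function $\mu\mapsto\hat F_c(2\pi n)$ has finitely many zeros in $[0,\bar\mu]$. Taking the union over $n$ proves (b).

In general, $\widehat{V'(\sigma_{c_*})}$ is analytic and not identically zero. So $(\mu,\Omega)\mapsto\hat F_{c_*}(\Omega/c_*)$ vanishes only on a closed null set. Off that set, $\Gamma$ is a nonzero analytic function on a neighborhood of $I$. With Theorem 3(b), this proves (c).

In Corollary 6, Lemma 8 and Theorem 4(a) show that the zeros of $\Gamma$ are exactly the $c_n$. The first two assertions then follow from Theorems 3(a) and 2(c), (d). For the third, $D=O(\varepsilon^2)$ and
$$H((1\pm\varepsilon)\Phi_{c_n})=E(c_n)\pm\varepsilon\,dH(\Phi_{c_n})\Phi_{c_n}+O(\varepsilon^2).$$
Here $dH(\Phi_{c_n})\Phi_{c_n}>0$ by convexity. Apply the second assertion and Theorem 3(c). ∎

### 5.4 Proof of Theorem 5

Let $\tau=\pi/(2k)$ and $F_0=V'(\sigma_c)=\sinh^2k\,\operatorname{sech}^2ky$. Then
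$$\hat F_0=2\pi c^2f,\qquad f(\xi)=\frac{\xi}{2\sinh\tau\xi}\le(|\xi|+C)e^{-\tau|\xi|}.$$
Fix $0<\alpha<\min(\beta,\frac12)$ with $\alpha\tau\le1$ on $I_1$. Put $\Xi=\min(|\xi|,\omega)$ and
$$g(\xi)=(1+\Xi)^3e^{-\tau\Xi},\qquad g_1(\xi)=\frac{g(\xi)}{(1+|\xi|)^2}.$$
These weights satisfy
$$g(\xi-\xi')\le Cg(\xi)e^{\tau\min(|\xi'|,\omega)},\qquad\int e^{\tau\Xi}g_1\le C\omega^2,\qquad g_1+f*g_1\le\Big(\frac16+\frac C{1+\Xi}\Big)g.\tag{5.11}$$
The first two bounds are immediate. For the third, let $0\le\xi\le\omega$. The part of the convolution over $[0,\xi]$ is at most
$$e^{-\tau\xi}\int_0^\xi(\xi-\xi'+C)(1+\xi')\,d\xi'=e^{-\tau\xi}\big(\tfrac16\xi^3+O((1+\xi)^2)\big),$$
and the rest is $O((1+\xi)e^{-\tau\xi})$. Now let $\xi>\omega$. The part over $\xi'<\omega$ is at most its value at $\xi=\omega$, since $f$ decreases on $[0,\infty)$. The rest is $O(\omega e^{-\tau\omega})$.

Let $\phi=\rho_c-\sigma_c$, $\Delta=F_c-F_0$, and
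$$Y=\sup_{\xi\in\mathbb R}\frac{|\hat\Delta(\xi+i\alpha)|}{g(\xi)}.$$
For fixed $c$ and $\omega$, $Y$ is continuous in $\mu$ and vanishes at $\mu=0$. Assume that $\omega^2Y\le\epsilon_1$ and $\mu\omega\le\epsilon_1$, where $\epsilon_1$ is a small constant. By (5.3), $|\hat F_c|\le C(1+\Xi)e^{-\tau\Xi}$ on $\mathbb R$ and on $\mathbb R+i\alpha$.

On the latter line, $|\xi^2/(\xi^2-\omega^2)|\le C(1+\Xi)^2/\omega$. So (3.3) gives
$$|c^2\hat\phi-S^2\hat\Delta|(\xi+i\alpha)\le C\frac\mu\omega\,g_1(\xi).$$
For large $|\xi|$ we have $|S(\xi+i\alpha)|^2\le5(1+|\xi|)^{-2}$. For bounded $\xi$ we use (3.4). Thus, for all $\xi$,
$$c^2|\hat\phi(\xi+i\alpha)|\le Y_1g_1(\xi),\qquad Y_1:=5Y+C\mu/\omega .$$
By (5.3) and (5.11), $|\phi|_{\tau,\omega}\le C\omega^2Y_1\le C\epsilon_1$.

Now write
$$\Delta=(1+F_0)(e^\phi-1)=(1+F_0)\,\phi\,(1+\chi),\qquad\chi=\frac{e^\phi-1-\phi}{\phi},$$
where $|\chi|_{\tau,\omega}\le C\epsilon_1$. Then (5.11) gives
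$$\frac{|\hat\Delta(\xi+i\alpha)|}{g(\xi)}\le\Big(\frac16+\frac C{1+\Xi}+C\epsilon_1\Big)Y_1 .$$
If $\epsilon_1$ is small and $\Xi$ exceeds a fixed large constant, the right side is at most $\frac2{11}Y_1$. For the remaining bounded set of $\xi$, (3.4) bounds the left side by $C\mu/\omega$. Hence $Y\le\frac{10}{11}Y+C\mu/\omega$, that is, $Y\le C\mu/\omega$.

When $\mu\omega$ is small enough, this improves the assumption $\omega^2Y\le\epsilon_1$. By continuity in $\mu$, the bound therefore holds without that assumption. Finally, (5.3) gives
$$|\hat\Delta(\omega)|\le CYg(\omega)\le C\mu\omega\,\hat F_0(\omega).$$
This is the first formula of the theorem. The second follows from $\mu\Omega^2=(1+\mu)^2\kappa$ and $2\tau\omega=\pi\Omega/\sinh k$. ∎
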